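\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{hyperref}
\hypersetup{colorlinks,citecolor=blue}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sB}{\mathcal B}
\newcommand{\sE}{\mathcal E}
\newcommand{\sH}{\mathcal H}
\newcommand{\sI}{\mathcal I}
\newcommand{\sN}{\mathcal N}
\newcommand{\eps}{\varepsilon}

\title[A K\"ahler Bishop inequality for geodesic balls]{Volume comparison and rigidity for geodesic balls in K\"ahler manifolds of positive Ricci curvature}
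\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a sharp Bishop inequality for geodesic balls, with complex projective space as the model, under a lower bound on the Ricci curvature alone. On a complete K\"ahler $n$-fold with $\Ric\geq 2(n+1)$, a ball of radius $R\leq\arctan(\delta\sqrt n)$ has at most the volume of the Fubini--Study ball of radius $R$, where $\delta>0$ is an absolute constant. Equality forces the two balls to be biholomorphically isometric. Nothing is assumed about the cut locus.

The model has diameter $\pi/2$, so the radii left out form an interval of length $O(n^{-1/2})$. If the volume of the manifold is below a universal fraction of the volume of $\CP^n$, the inequality holds for every radius. The proof replaces the gradient of the distance function by the flux of a linear drift--diffusion equation.
\end{abstract}
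\maketitle

\section{Introduction}

Throughout, manifolds are connected and have empty boundary. Bishop's theorem says that a lower bound on the Ricci curvature bounds the volume of every geodesic ball by the volume of the corresponding ball in a real space form. For K\"ahler manifolds of positive Ricci curvature and complex dimension $n\geq2$ this bound is never attained, and the natural model is the Fubini--Study metric on $\CP^n$. We scale it so that
\[
\Ric=2(n+1)g.
\]
Its holomorphic sectional curvature is then $4$, its diameter is $\pi/2$, and its balls of radius $R$ have volume
\[
V_n(R)=\frac{\pi^n}{n!}\sin^{2n}R,\qquad 0\leq R\leq\frac\pi2 .
\]
For larger $R$ we put $V_n(R)=\Vol(\CP^n)$.

The total volume is now well understood. Zhang \cite{KZhang}, extending the K\"ahler--Einstein case of Fujita \cite{Fujita}, showed that a compact K\"ahler $n$-fold with $\Ric\geq2(n+1)g$ has volume at most $\Vol(\CP^n)$. Datar and Seshadri \cite{DS} obtained the same bound under a condition which also covers holomorphic sectional curvature at least $4$. Under the latter hypothesis, Ge and Zhang \cite{GZ} then extended the comparison to all geodesic balls.

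For the Ricci curvature, which is Bishop's own hypothesis, much less is known about balls. The comparison theorems of Nayatani \cite{Nayatani}, Li and Wang \cite{LW}, Ni and Zheng \cite{NZ}, and Fan, Xiong and Yang \cite{FXY} all need further curvature bounds. Liu \cite{Liu11} asked what remains true under a Ricci bound alone. He proved relative volume comparison for real analytic metrics, up to a small radius which depends on the manifold and the centre. Xiao and Zhou \cite{XZ} recently proved a sharp comparison at all scales for domains defined by a Green function; these are in general not geodesic balls. The difficulty is that the comparison is false along individual geodesics. Even on $\CP^1\times\CP^1$, the volume density exceeds that of $\CP^2$ in some directions \cite[Proposition~1.4]{XZ}; see also \cite{Liu11,FXY}. One must therefore average over directions, and the averaging has to survive the cut locus.

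Our main result carries this out for a range of radii which exhausts $(0,\pi/2)$ as the dimension grows.

\begin{theorem}\label{thm:main}
There is an absolute constant $\delta>0$ with the following property. Let $(X,g,J)$ be a complete K\"ahler manifold of complex dimension $n$, let $p\in X$, and let
\[
0<R\leq\arctan(\delta\sqrt n).
\]
If $\Ric\geq2(n+1)g$ on $B(p,R)$, then
\[
\Vol B(p,R)\leq V_n(R).
\]
Equality holds exactly when $B(p,R)$ is biholomorphically isometric to a ball of radius $R$ in $\CP^n$.
\end{theorem}

Since $\arctan(\delta\sqrt n)\geq\frac\pi2-\frac1{\delta\sqrt n}$, every fixed radius $R<\pi/2$ is allowed once $n$ is large. At the largest allowed radius, the model ball fills a fraction of $\CP^n$ that is bounded below independently of $n$. This gives a statement with no restriction on the radius.

\begin{corollary}\label{cor:main}
There is an absolute constant $c_0>0$ such that, on every compact K\"ahler $n$-fold $X$ with $\Ric\geq2(n+1)g$,
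\[
\min\bigl\{\Vol B(p,R),\ c_0\Vol(\CP^n)\bigr\}\leq V_n(R)
\]
for all $p\in X$ and $R>0$. In particular, if
\[
\Vol(X)\leq c_0\Vol(\CP^n)\qquad\text{or}\qquad c_1(X)^n\leq c_0(n+1)^n,
\]
then $\Vol B(p,R)\leq V_n(R)$ for all $p$ and all $R$.
\end{corollary}

For example, a smooth Fano hypersurface of degree $d$ in $\CP^{n+1}$ has
\[
c_1(X)^n=d(n+2-d)^n\leq de^{-(d-1)/2}(n+1)^n.
\]
So once $d$ exceeds an absolute constant, the comparison holds at every radius for every K\"ahler metric on it with $\Ric\geq2(n+1)g$.

We do not settle the case in which both $R>\arctan(\delta\sqrt n)$ and $\Vol(X)>c_0\Vol(\CP^n)$. In particular, the argument does not reprove Zhang's theorem. We have not tried to compute $\delta$.

\subsection{Outline of the proof of Theorem \ref{thm:main}}

Let $r=d(p,\cdot)$. On the model ball there is a radial field $T(r)\nabla r$ which has divergence $-1$, vanishes on the boundary, and has flux $V_n(R)$ at the centre. We look for a field on $B(p,R)$ with divergence at most $-1$ and no larger flux.

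The raw material is the Bochner formula for a gradient field and for its image under $J$. In the setting of Ricci lower bounds, this pair of identities goes back in equivalent forms to Munteanu \cite{Munteanu} and Liu \cite{Liu14}. Xiao and Zhou \cite{XZ} combine the two, with weights that cancel the linear terms at the model, to obtain a field of divergence at most $-1$. We do the same, with weights that depend on $r$ and $R$.

These identities cannot be applied to $r$, whose Hessian is not square integrable across the cut locus. The new ingredient is to apply them to
\[
G=\psi\nabla r+\frac{\nabla\psi}{f(r)},\qquad\text{where}\qquad\dv(TG)=-1 .
\]
This is a linear equation for $\psi$, with drift along the geodesics from $p$ and diffusivity $1/f$. Although $\nabla r$ jumps across the cut locus, $G$ is a radial multiple of the gradient of a $W^{2,2}$ function.

The error $W=G-\psi\nabla r$ is controlled by differentiating $|W|^2$ along geodesics, in the spirit of the segment inequality of Cheeger and Colding \cite{CC}. This step uses the Riemannian Laplacian comparison, which is not sharp on $\CP^n$. We apply it only to a nonnegative quantity that vanishes to second order at the model, so the final estimate stays sharp. The diffusivity must be small enough for this step and large enough for the identity for $JG$. Both requirements are met when $f$ is about $2(n-1)^2\cot^3r$ away from the boundary.

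\subsection{Organisation of the paper}

Section~\ref{sec:weights} constructs the weights and Section~\ref{sec:drift} constructs $G$. The pointwise inequality is proved in Section~\ref{sec:bochner}. In Section~\ref{sec:proof} we integrate it and examine the case of equality.

\subsection*{Conventions}
Traces and norms are real, $|\cdot|$ is the Hilbert--Schmidt norm on tensors, and symmetric endomorphisms are identified with bilinear forms. For $n=1$ the theorem is Bishop's, so we assume $n\geq2$. For $0<r\leq R$ put
\[
t=\tan r,\qquad \alpha=\cot r-\tan r,\qquad\theta=\cot r+\tan r,
\]
\[
b=(2n-2)\cot r,\qquad m=\alpha+b,\qquad M=m+t=(2n-1)\cot r .
\]
Thus $\Delta r=m$ on $\CP^n$ and $\Delta r=M$ on the unit sphere $S^{2n}$. A prime denotes $d/dr$. We have
\begin{equation}\label{eq:model}
m'=-\alpha^2-b/t-2(n+1),\qquad b'=-b\theta .
\end{equation}
Constants implied by $O(\cdot)$ are absolute: they do not depend on $n$, $r$, $R$, $X$ or $\delta$. We take $\delta\leq1/10$ and decrease it finitely many times. The hypothesis $\tan^2R\leq\delta^2n$ gives
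\begin{equation}\label{eq:small}
t\leq\delta^2b,\qquad|\alpha|\leq\theta\leq b,\qquad 2t\leq m\leq M\leq\tfrac32b .
\end{equation}

\section{Radial weights}\label{sec:weights}

Define
\begin{equation}\label{eq:T}
T=\frac{t}{2n}\left(\frac{\sin^{2n}R}{\sin^{2n}r}-1\right),
\qquad\text{so that}\qquad T'+mT=-1,\quad T(R)=0 .
\end{equation}
Let $y,k$ solve the linear system
\begin{equation}\label{eq:ode}
y'=(\alpha-b)y+bk-T,\qquad k'=2\theta k-2ty,\qquad y(R)=k(R)=0 .
\end{equation}

\begin{lemma}\label{lem:yk}
On $(0,R)$ we have
\[
0<\theta y\leq T,\qquad 0\leq bk\leq2ty,\qquad \frac{T^2}{2(1+MT)}\leq y\leq\frac{T^2}2 .
\]
\end{lemma}

\begin{proof}
For $r\leq\sigma\leq R$ put $\vartheta=(\sin\sigma/\sin r)^{2n}$ and
\[
y_\sigma=\frac{(\vartheta-1)\sin^2r}{2n},\qquad
k_\sigma=\frac{t^2\bigl((\vartheta+n-1)\sin^2r-n\sin^2\sigma\bigr)}{2n(n-1)} .
\]
These functions vanish at $r=\sigma$. Differentiation shows that they satisfy the two equations in \eqref{eq:ode} with $T$ replaced by
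\[
T_\sigma=t\left(\frac{\vartheta-1}{2n}+\cos^2\sigma\right)=\theta y_\sigma+t\cos^2\sigma .
\]
With $d\mu=\dfrac{\sin^{2n-1}R\,\cos R}{\sin^{2n}\sigma\,\cos^2\sigma}\,d\sigma$ we have
\[
\int_r^RT_\sigma\,d\mu
=\frac{t\sin^{2n-1}R\,\cos R}{2n}
\Bigl[\bigl(\sin^{-2n}r-\sin^{-2n}\sigma\bigr)\tan\sigma\Bigr]_{\sigma=r}^{\sigma=R}=T .
\]
Hence $y=\int_r^Ry_\sigma\,d\mu$ and $k=\int_r^Rk_\sigma\,d\mu$, and so $0<\theta y\leq T$.

Since $(k/t^2)'=-2y/t$, we have $k\geq0$. By \eqref{eq:T} and \eqref{eq:ode}, the functions $z_1=2y-bk/t$ and $z_2=T^2/2-y$ satisfy
\[
z_1'+2tz_1=2(\theta y-T)\leq0,\qquad
z_2'+2mz_2=-(b+3\alpha)y-bk\leq0 .
\]
Both vanish at $R$, so both are nonnegative on $(0,R)$.

Finally, $y'\leq(\theta-b)y-T\leq-T$. The function $T$ is decreasing, and on $[r,R]$ its slope is at least $-1-M(r)T(r)$. Therefore
\[
y(r)\geq\int_r^RT\geq\frac{T(r)^2}{2(1+M(r)T(r))} .\qedhere
\]
\end{proof}

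The remaining weights are
\begin{equation}\label{eq:Pi}
\Pi=2\alpha y-y'=my-bk+T
\end{equation}
and
\[
f_0=\frac{b^2}{2t},\qquad f=f_0+\frac1{\delta T},\qquad\beta=f+\frac{f'}f,\qquad Q=fy,\qquad\eps=\frac{\Pi}{3Q} .
\]
We measure their sizes in terms of
\[
\Gamma=fT,\qquad\Gamma_1=f_0T+\frac1{2\delta},\qquad A=\frac{b^2y}2=f_0ty,\qquad\kappa=2f_0k .
\]
Lemma~\ref{lem:yk} and \eqref{eq:small} give at once
\begin{equation}\label{eq:easy}
\Pi>0,\qquad k\leq2\delta^2y,\qquad0\leq\kappa\leq2by,\qquad\Gamma\geq\Gamma_1\geq\max\{A,\Gamma/2\}.
\end{equation}

\begin{lemma}\label{lem:sizes}
The following hold on $(0,R)$.
\begin{enumerate}
\item[(a)] $bT$, $T^2/y$ and $\theta\Pi$ are $O(\delta\Gamma)$. Also $\Gamma=O(\delta f^2y)$ and $\eps=O(\delta)$.
\item[(b)] $\Pi=by+O(T)$ and $\Pi^2/y=2A+O(\delta\Gamma)$.
\item[(c)] $y(\beta-f)=O(T)$ and $\beta=f(1+O(\delta))$.
\item[(d)] $2Q-y'-2\beta y=\Pi+O(T)$ and $k'+2\beta k=\kappa+O(T)$.
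\item[(e)] $Q'+MQ-\beta(y'+\Pi)\leq-\Gamma_1+O(\delta\Gamma)$ and $Q'+MQ\leq O(\Gamma)$.
\item[(f)] $\beta k'\leq-2A+O(\delta\Gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:small}, $b\leq2\delta^2f_0$. Hence $1+bT\leq\delta\Gamma$ and $T^2/y\leq2+3bT\leq3\delta\Gamma$. Next, $\Pi-by=\alpha y-bk+T=O(T)$, because $|\alpha|y$ and $ty$ are at most $\theta y\leq T$. Parts (a) and (b) follow from these facts and the identities
\[
\frac{\Gamma}{f^2y}=\frac{T}{fy}=\frac{T^2/y}{\Gamma},\qquad 3\eps=\frac{T\Pi/y}{\Gamma}.
\]

We have $f'=-3\theta f_0+(1+mT)/(\delta T^2)$. Since $y\leq T^2/2$ and $m\leq3\delta^2f_0$,
\begin{equation}\label{eq:fprime}
0\leq yf'+3\theta f_0y\leq\frac1{2\delta}+O(\delta\Gamma).
\end{equation}
Thus $yf'=O(\Gamma)$, which gives (c). Part (d) follows from
\begin{align*}
2Q-y'-2\beta y&=\Pi-2\alpha y-2(\beta-f)y,\\
k'+2\beta k&=\kappa+2\theta k-2ty+2(\beta-f)k+\frac{2k}{\delta T},
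\end{align*}
together with $k\leq2\delta^2y\leq\delta^2T^2$.

For (e), note that $y'+My=(2\alpha+t)y+bk-T$ and
\[
\beta(y'+\Pi)=2\alpha\beta y=2\alpha fy+O(\delta\Gamma)=O(\Gamma).
\]
Hence
\begin{align*}
Q'+MQ-\beta(y'+\Pi)&=yf'+f(ty+bk-T)+O(\delta\Gamma)\\
&\leq yf'+3fty-\Gamma+O(\delta\Gamma).
\end{align*}
Here $fty\leq\theta f_0y+tT/(2\delta)=\theta f_0y+O(\delta\Gamma)$. By \eqref{eq:fprime} the right side is at most $\frac1{2\delta}-\Gamma+O(\delta\Gamma)$, and (e) follows. Finally,
\[
\beta k'=-2\beta ty+2\beta\theta k\leq-2(1-O(\delta))f_0ty+O(\delta^2\Gamma),
\]
which is (f).
\end{proof}

\section{A drift--diffusion substitute for the radial field}\label{sec:drift}

Let $X$, $p$ and $R$ be as in Theorem~\ref{thm:main}. Put $B=B(p,R)$ and $B^*=B\setminus\{p\}$, and write $\nu=\nabla r$ off the cut locus. Unmarked integrals are over $B^*$ with respect to Riemannian volume.

The cut locus enters the proof of the volume bound only through the following form of the Riemannian Laplacian comparison.

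\begin{lemma}\label{lem:cut}
Let $q\geq0$ have compact support in $B^*$. Suppose that $q$ is locally absolutely continuous, before the cut point, along almost every geodesic from $p$, and that $q$ and $\partial_rq$ are integrable. Then
\[
\int(\partial_rq+Mq)\geq0 .
\]
\end{lemma}

\begin{proof}
Let $\mathcal J$ be the volume density in polar coordinates. Since $\Ric\geq(2n-1)g$ on $B$, we have $\partial_r\mathcal J\leq M\mathcal J$ before the cut point. Along almost every geodesic, and for $s$ less than both $R$ and the cut time,
\[
0\leq(q\mathcal J)(s)\leq\int_0^s(\partial_rq+Mq)\mathcal J\,dr .
\]
Let $s$ increase to its upper limit and integrate over the directions.
\end{proof}

Put
\[
\lambda=2t+\frac1{r(2-\log r)^2} .
\]
This function is integrable on $(0,R)$. Since $\theta\geq1/r$, it satisfies $2t\leq\lambda\leq3\theta\leq f/4$.

\begin{proposition}\label{prop:G}
There is a locally Lipschitz function $\psi$ on $B^*$ such that the fields
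\[
W=\frac{\nabla\psi}f,\qquad G=\psi\nu+W
\]
satisfy $\dv(TG)=-1$ on $B^*$ and
\begin{equation}\label{eq:energy}
\int\Bigl(\Gamma|W|^2+(1+\lambda T)\psi^2\Bigr)<\infty .
\end{equation}
If $F'=f$, then $w=e^{F(r)}\psi$ belongs to $C^1\cap W^{2,2}_{\mathrm{loc}}(B^*)$ and
\begin{equation}\label{eq:gradient}
G=\frac{\nabla w}{fe^F}.
\end{equation}
In particular $G$ is continuous and belongs to $W^{1,2}_{\mathrm{loc}}(B^*)$.
\end{proposition}

\begin{proof}
Let $\sH$ be the Hilbert space of those $\psi\in W^{1,2}_{\mathrm{loc}}(B^*)$ for which
\[
\|\psi\|^2=\int\Bigl(\frac Tf|\nabla\psi|^2+(1+\lambda T)\psi^2\Bigr)
\]
is finite. This is the integral in \eqref{eq:energy}. The function $\varpi=\exp\int_0^r\lambda$ is bounded and at least $1$. For $\psi\in\sH$, and $\xi$ Lipschitz with compact support in $B^*$, put
\[
\sE(\psi,\xi)=\int T\Bigl\langle\psi\nu+\frac{\nabla\psi}f,\nabla(\varpi\xi)\Bigr\rangle .
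\]
Then
\[
\sE(\xi,\xi)=\int\varpi T\Bigl(\xi\,\partial_r\xi+\lambda\xi^2+\frac{|\nabla\xi|^2+\lambda\xi\,\partial_r\xi}f\Bigr).
\]
Lemma~\ref{lem:cut}, applied to $q=\varpi T\xi^2/2$, gives
\[
\int\varpi T\xi\,\partial_r\xi\geq\frac12\int\varpi(1-tT-\lambda T)\xi^2 .
\]
Also $\lambda|\xi\,\partial_r\xi|/f\leq|\nabla\xi|^2/(2f)+\lambda\xi^2/8$ and $t\leq\lambda/2$. Hence $\sE(\xi,\xi)\geq\|\xi\|^2/8$.

We now use Lions' form of the Lax--Milgram argument. For each $\xi$ there is $\mathcal L\xi\in\sH$ with $\sE(\cdot,\xi)=\langle\cdot,\mathcal L\xi\rangle_{\sH}$, and we have shown that $\|\mathcal L\xi\|\geq\|\xi\|/8$. So $\mathcal L\xi\mapsto\int\varpi\xi$ is a well defined bounded functional on a subspace of $\sH$, and it is represented by some $\psi\in\sH$. The resulting identity $\sE(\psi,\xi)=\int\varpi\xi$ is the weak form of $\dv(TG)=-1$.

Formula \eqref{eq:gradient} is the product rule. It turns the equation into
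\[
\dv\bigl(Tf^{-1}e^{-F}\,\nabla w\bigr)=-1,
\]
whose coefficient is positive and locally Lipschitz on $B^*$. Interior elliptic regularity \cite[Chapters~8 and~9]{GT} gives $w\in W^{2,s}_{\mathrm{loc}}$ for every $s<\infty$. Thus $w$ is $C^1$ and $\psi$ is locally Lipschitz.
\end{proof}

On the model one can take $\psi=1$, so that $G=\nu$ and $W=0$.

\section{A weighted Bochner type inequality}\label{sec:bochner}

Pointwise statements in this section hold almost everywhere on $B^*$. Decompose
\[
G=u\nu+Y,\qquad Y=\eta J\nu+Y_0,\qquad Y_0\perp\nu,\,J\nu,
\]
and put $\rho=u-\psi$, so that $W=\rho\nu+Y$. By \eqref{eq:gradient},
\[
\nabla_UG=\frac{\nabla_U\nabla w}{fe^F}-\beta\langle U,\nu\rangle G .
\]
It follows that
\begin{equation}\label{eq:S}
\nabla_UG=SU+\beta\langle U,Y\rangle\nu
\end{equation}
with $S$ symmetric. Let $S_0$ be the Hessian that $r$ would have on the model: its eigenvalues are $0$ on $\nu$, $\alpha$ on $J\nu$, and $1/t$ on their orthogonal complement. Write
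\[
S=uS_0+D,\qquad h=D(\nu,\nu),\qquad\zeta=\tr D .
\]
Since $\dv G=\tr S=mu+\zeta$, the equation $\dv(TG)=-1$ becomes
\begin{equation}\label{eq:zeta}
T\zeta=u-1 .
\end{equation}

For a vector field $U$ put $\sB(U)=(\dv U)U-\nabla_UU$. The Bochner formula is
\begin{equation}\label{eq:bochner}
\dv\sB(U)=(\dv U)^2-\tr(\nabla U\circ\nabla U)-\Ric(U,U).
\end{equation}
By approximation it holds in the sense of distributions for $U\in W^{1,2}_{\mathrm{loc}}$. We define
\begin{align*}
\varphi&=\operatorname{sgn}(\psi)\min\bigl\{|G|,\,(1+\eps)|\psi|\bigr\},\\
Z&=(y-k)\sB(G)+k\sB(JG)+2TG-\Pi\varphi G,\\
q&=Q|W|^2+\Pi u(\varphi-u).
\end{align*}
The function $\varphi$ is the truncation of $(1+\eps)\psi$ to the interval $[-|G|,|G|]$, so it is continuous and in $W^{1,2}_{\mathrm{loc}}$. Hence the distributional divergence of $Z$ is locally integrable on $B^*$, including across the cut locus. The field described in the introduction is $Z+q\nu$.

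\begin{proposition}\label{prop:key}
If $\delta$ is a sufficiently small absolute constant, then $q\geq0$ and
\begin{equation}\label{eq:key}
\sI:=1+\dv Z+\partial_rq+Mq\leq-\frac1{100}\bigl(y|D|^2+\Gamma|W|^2\bigr).
\end{equation}
Moreover, with a constant $C_n$ depending only on $n$,
\begin{equation}\label{eq:flux}
\bigl|\langle Z,\nu\rangle+q-T(2u-u^2)\bigr|\leq C_n\bigl(y|G||D|+Q|W|^2\bigr).
\end{equation}
\end{proposition}

We first record the properties of the truncation and compute the divergence.

\begin{lemma}\label{lem:phi}
If $\eps\leq1/10$, then
\[
q\geq0,\qquad u(\varphi-u)\leq\tfrac12|Y|^2,\qquad(\varphi-u)^2\leq4\rho^2+2\eps|Y|^2 .
\]
\end{lemma}

\begin{proof}
The assertions are unchanged if $\psi$ and $G$ both change sign, so assume $\psi\geq0$. Recall that $q/Q=|W|^2+3\eps u(\varphi-u)$.

Suppose $\varphi=|G|$. If $u\geq0$, then clearly $q\geq0$. If $u<0$, then $|\rho|\geq|u|$, so $|u(\varphi-u)|\leq2|G|^2\leq2|W|^2$, and again $q\geq0$. Suppose instead that $\varphi=(1+\eps)\psi$. Then
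\[
q/Q\geq(1-3\eps)\rho^2-3(1-\eps)\rho\,(\eps\psi)+3(\eps\psi)^2\geq0,
\]
because the discriminant $9\eps^2+18\eps-3$ is negative.

The second inequality is clear if $u<0$. If $u\geq0$, it follows from $u(|G|-u)\leq(|G|^2-u^2)/2$.

For the third, if $\varphi<u$, then $\varphi=(1+\eps)\psi$ and $0<u-\varphi\leq\rho$. If $\varphi\geq u$, then $0\leq\varphi-u\leq\eps\psi+|\rho|$, which suffices when $\eps\psi\leq|\rho|$. In the remaining case $u\geq\psi/2$ and $\varphi-u\leq2\eps\psi\leq4\eps u$. Hence $(\varphi-u)^2\leq4\eps u(\varphi-u)\leq2\eps|Y|^2$.
\end{proof}

\begin{lemma}\label{lem:div}
Inequality \eqref{eq:flux} holds, and
\begin{equation}\label{eq:div}
\begin{aligned}
\sI\leq{}&-y\zeta^2-(y-2k)|D|^2+(Q'+MQ-2fQ)\rho^2+2Q\rho h\\
&+\bigl(Q'+MQ-\beta(y'+\Pi)\bigr)|Y|^2+\beta k'|Y_0|^2\\
&+(2Q-y'-2\beta y-\Pi)\,D(\nu,Y)\\
&+(k'+2\beta k)\bigl(D(\nu,Y_0)+D(J\nu,JY_0)\bigr)\\
&+\Pi(\varphi-u)(h-\zeta+tu)+\sN,
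\end{aligned}
\end{equation}
where
\[
\sN=\Pi\bigl(\beta|Y|^2+D(\nu,Y)-\langle Y,\nabla\varphi\rangle\bigr).
\]
\end{lemma}

\begin{proof}
For a symmetric tensor write $\widehat S=S(J\cdot,J\cdot)$. The K\"ahler condition gives $\nabla(JG)=J\nabla G$ and $\Ric(JG,JG)=\Ric(G,G)$. By \eqref{eq:S} we have $\dv(JG)=\beta\eta$. From \eqref{eq:S} and \eqref{eq:bochner},
\begin{align*}
\dv\sB(G)&=(\tr S)^2-|S|^2-2\beta S(\nu,Y)-\Ric(G,G),\\
\dv\sB(JG)&=\langle S,\widehat S\rangle+2\beta\widehat S(\nu,Y)-\Ric(G,G),\\
\langle\sB(G),\nu\rangle&=u(\tr S-h)-S(\nu,Y)-\beta|Y|^2,\\
\langle\sB(JG),\nu\rangle&=uS(J\nu,J\nu)+\widehat S(\nu,Y)-\beta\eta^2 .
\end{align*}
Note that $S_0(\nu,Y)=\widehat S_0(\nu,Y)=0$. The last two identities give \eqref{eq:flux}, since $(y-k)m+k\alpha=\Pi-T$ and the terms containing $\varphi$ cancel.

Let $Z_1=(y-k)\sB(G)+k\sB(JG)$. In $\dv Z_1$ we substitute $S=uS_0+D$ and use $\Ric(G,G)\geq2(n+1)u^2$. There are four kinds of terms.

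\emph{Terms in $u^2$.} Their coefficient is
\[
(y-k)\Bigl(m^2-\alpha^2-\frac bt\Bigr)+\frac{kb}t-2(n+1)y+y'm-k'b .
\]
By \eqref{eq:model} this equals $(ym-kb)'+m(ym-kb)$. By \eqref{eq:T} and \eqref{eq:Pi} it is therefore $\Pi'+m\Pi+1$.

\emph{Terms in $uD$.} Put $a=D(J\nu,J\nu)$ and $d=\zeta-h-a$. These terms are $u$ times
\[
2(y-k)\Bigl(m\zeta-\alpha a-\frac dt\Bigr)+2k\Bigl(\alpha h+\frac dt\Bigr)+(y'-k')(\zeta-h)+k'a .
\]
Eliminating $a$, and then using \eqref{eq:ode}, we get
\[
(2\theta k-2ty-k')\,d+(2\alpha y-y')\,h+\bigl(2b(y-k)+y'\bigr)\zeta=\Pi h+(\Pi-2T)\zeta .
\]

\emph{Terms quadratic in $D$.} These are
\[
(y-k)(\zeta^2-|D|^2)+k\langle D,\widehat D\rangle\leq y\zeta^2-(y-2k)|D|^2 .
\]

\emph{Terms containing $Y$.} Since $(D+\widehat D)(\nu,J\nu)=0$, these are
\begin{multline*}
-(y'+2\beta y)D(\nu,Y)+(k'+2\beta k)\bigl(D(\nu,Y_0)+D(J\nu,JY_0)\bigr)\\
-\beta y'|Y|^2+\beta k'|Y_0|^2 .
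\end{multline*}

We turn to the rest of $\sI$. From $\nabla_\nu\nu=0$ and \eqref{eq:S} we get $\partial_ru=h$ and $\nabla_\nu W=D\nu-f\rho\nu$. Therefore
\[
(\partial_r+M)(Q|W|^2)=(Q'+MQ)|W|^2+2Q\bigl(\rho h+D(\nu,Y)-f\rho^2\bigr)
\]
and
\begin{multline*}
-\dv(\Pi\varphi G)+(\partial_r+M)\bigl(\Pi u(\varphi-u)\bigr)\\
=-(\Pi'+m\Pi)u^2-\Pi u(h+\zeta)+\Pi(\varphi-u)(h-\zeta+tu)-\Pi\langle Y,\nabla\varphi\rangle .
\end{multline*}
Add all these contributions to $1+\dv(2TG)=-1$. By \eqref{eq:zeta} and Lemma~\ref{lem:yk}, the constant term and the terms in $u^2$, $uh$ and $u\zeta$ sum to
\[
-1+u^2-2Tu\zeta=-(u-1)^2=-T^2\zeta^2\leq-2y\zeta^2 .
\]
This gives \eqref{eq:div}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Since $\eps=O(\delta)$, Lemma~\ref{lem:phi} applies. It remains to estimate the right side of \eqref{eq:div}. That expression is unchanged when $\psi$ is replaced by $-\psi$, and we shall not use \eqref{eq:zeta} again. So we may assume $\psi\geq0$ at the point in question.

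Call a term \emph{negligible} if it is $O(\delta)(\Gamma|Y|^2+f^2y\rho^2)$, and write $\preceq$ for inequality up to negligible terms. By Lemmas~\ref{lem:sizes} and~\ref{lem:phi}, the quantities
\[
\frac{T^2}y|Y|^2,\qquad\theta\Pi|Y|^2,\qquad\Gamma\rho^2,\qquad\frac{\Pi^2}y(\varphi-u)^2
\]
are negligible. Young's inequality, together with $u(\varphi-u)\leq|Y|^2/2$, gives
\begin{align*}
O(T)|D||Y|&\preceq\tfrac1{200}y|D|^2,\\
\Pi(\varphi-u)(h-\zeta+tu)&\preceq\tfrac1{200}y|D|^2+y\zeta^2,\\
2Q\rho h&\leq\tfrac23yh^2+\tfrac32f^2y\rho^2 .
\end{align*}
We may also assume $2k\leq y/100$. Inserting these bounds and Lemma~\ref{lem:sizes}(d)--(f) in \eqref{eq:div}, we obtain
\begin{equation}\label{eq:reduced}
\begin{aligned}
\sI\preceq{}&-\tfrac{98}{100}y|D|^2+\tfrac23yh^2-\tfrac12f^2y\rho^2-\Gamma_1|Y|^2-2A|Y_0|^2\\
&+\kappa\bigl(D(\nu,Y_0)+D(J\nu,JY_0)\bigr)+\sN .
\end{aligned}
\end{equation}

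To estimate $\sN$, recall that two Sobolev functions have the same gradient almost everywhere on the set where they agree.

\emph{Case 1: $\varphi=|G|$.} If $G=0$, then $\sN=0$. Otherwise put $\gamma=\varphi-u\geq0$. By \eqref{eq:S},
\[
|G|\,\langle Y,\nabla\varphi\rangle=uD(\nu,Y)+D(Y,Y)+uS_0(Y,Y)+\beta u|Y|^2,
\]
and so
\[
\sN=\frac\Pi{|G|}\Bigl(\gamma\beta|Y|^2+\gamma D(\nu,Y)-D(Y,Y)-uS_0(Y,Y)\Bigr).
\]
We have $|Y|^2\leq2\gamma|G|$. Since $|G|\leq(1+\eps)\psi$, we also have $\gamma\leq\eps|G|+|\rho|$. Hence
\[
\sN\leq\eps\beta\Pi|Y|^2+2\beta\Pi\gamma|\rho|+3\Pi\gamma|D|+\theta\Pi|Y|^2 .
\]
Now $\eps\beta\Pi=\frac\beta f\cdot\frac{\Pi^2}{3y}=\frac23A+O(\delta\Gamma)$, and $\Pi^2\gamma^2/y$ is negligible. Thus
\begin{equation}\label{eq:case1}
\sN\preceq\tfrac23A|Y|^2+\tfrac14f^2y\rho^2+\tfrac1{100}y|D|^2 .
\end{equation}

\emph{Case 2: $\varphi=(1+\eps)\psi$.} Since $\eps$ is radial, $\langle Y,\nabla\varphi\rangle=(1+\eps)f|Y|^2$. Hence
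\[
\sN=\Pi D(\nu,Y)+\Bigl(\Pi(\beta-f)-\frac{\Pi^2}{3y}\Bigr)|Y|^2 .
\]
Here $\Pi=by+O(T)$ and $\Pi(\beta-f)=O(bT+T^2/y)=O(\delta\Gamma)$. Thus
\begin{equation}\label{eq:case2}
\sN\preceq by\,D(\nu,Y)-\tfrac23A|Y|^2+\tfrac1{100}y|D|^2 .
\end{equation}

Write $Y_0=|Y_0|E$, where $E$ is a unit vector orthogonal to $\nu$ and $J\nu$. Then
\[
|D|^2\geq h^2+2D(\nu,J\nu)^2+2D(\nu,E)^2+2D(J\nu,JE)^2 .
\]
We use $\frac{95}{100}y|D|^2$ to absorb $\frac23yh^2$ and the terms linear in $D$. For the latter, since $b^2y=2A$, we have for all real $s$ and $x$
\[
s\,by\,x-\tfrac{19}{10}yx^2\leq\tfrac5{19}As^2 .
\]
Recall that $0\leq\kappa\leq2by$. Apart from $-\Gamma_1$, the coefficients of $\eta^2$ and $|Y_0|^2$ that result from \eqref{eq:reduced}--\eqref{eq:case2} are therefore at most
\[
\begin{array}{c|c|c}
&\eta^2&|Y_0|^2\\ \hline
\rule{0pt}{14pt}\text{Case 1}&\frac23A&\bigl(\frac5{19}(2^2+2^2)+\frac23-2\bigr)A=\frac{44}{57}A\\[5pt]
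\text{Case 2}&\bigl(\frac5{19}-\frac23\bigr)A&\bigl(\frac5{19}(3^2+2^2)-\frac23-2\bigr)A=\frac{43}{57}A
\end{array}
\]
All four entries are at most $\frac45\Gamma_1$, and $\Gamma_1\geq\Gamma/2$. In both cases, then,
\[
\sI\preceq-\tfrac2{100}y|D|^2-\tfrac14f^2y\rho^2-\tfrac1{10}\Gamma|Y|^2 .
\]
For a small absolute $\delta$, the negligible terms cost at most half of the last two terms, and $f^2y\geq\Gamma$. Since $|W|^2=\rho^2+|Y|^2$, this proves \eqref{eq:key}.
\end{proof}

\section{Completing the proof}\label{sec:proof}

\subsection{Proof of the volume bound in Theorem \ref{thm:main}}

For large $L$, define a Lipschitz cutoff $\chi=\chi_L(r)$ as follows. It vanishes for $r\leq e^{-2L}$ and for $r\geq R-1/L$, and equals $1$ on $[e^{-L},R-2/L]$. It is affine in $\log r$ on the inner layer $[e^{-2L},e^{-L}]$, and affine in $r$ on the outer layer $[R-2/L,R-1/L]$.

We have $\int\dv(\chi^2Z)=0$. Lemma~\ref{lem:cut} applies to $\chi^2q$. Indeed, $q$ is a nonnegative, locally Lipschitz function of $r,\psi,|G|,u$. These are locally bounded on $B^*$, they are Sobolev functions off the cut locus, and their radial derivatives belong to $L^2_{\mathrm{loc}}(B^*)$. Adding the two statements and using \eqref{eq:key}, we get
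\[
\int\chi^2\Bigl(1+\frac{y|D|^2+\Gamma|W|^2}{100}\Bigr)\leq\int(\chi^2)'\bigl(\langle Z,\nu\rangle+q\bigr).
\]
By \eqref{eq:flux} and Young's inequality, with a new constant $C_n$,
\begin{multline}\label{eq:cutoff}
\int\chi^2\Bigl(1+\frac{y|D|^2+\Gamma|W|^2}{200}\Bigr)\\
\leq\int(\chi^2)'\,T(2u-u^2)+C_n\int\Bigl(y\chi'^2|G|^2+Q|\chi'||W|^2\Bigr).
\end{multline}
To estimate the right side we use $|G|^2\leq2\psi^2+2|W|^2$ and $\Gamma\geq\max\{1,\lambda T\}$.

On the outer layer $|\chi'|=L$, while $T\leq R-r\leq2/L$, $y\leq T^2/2$ and $Q\leq\Gamma T/2$. Both integrands on the right of \eqref{eq:cutoff} are thus bounded there by an absolute multiple of $1+\psi^2+\Gamma|W|^2$. By \eqref{eq:energy}, the contribution of this layer tends to zero as $L\to\infty$.

On the inner layer $\chi'=1/(rL)$ and $y\leq T/\theta\leq rT$. Hence
\[
Q\chi'\leq\frac\Gamma L,\qquad y\chi'^2\leq\frac T{rL^2}=O(\lambda T).
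\]
By \eqref{eq:energy} again, this layer contributes $o(1)$ to the last integral in \eqref{eq:cutoff}. For the other integral we use $2u-u^2\leq1$ and Bishop's bound $\mathcal J\leq\sin^{2n-1}r$. By \eqref{eq:T}, the contribution is at most
\[
|S^{2n-1}|\int_{e^{-2L}}^{e^{-L}}(\chi^2)'\,T\sin^{2n-1}r\,dr
\leq\frac{|S^{2n-1}|\sin^{2n}R}{2n\cos(e^{-L})}=\frac{V_n(R)}{\cos(e^{-L})}.
\]
Letting $L\to\infty$ and using Fatou's lemma, we conclude that
\begin{equation}\label{eq:final}
\Vol B(p,R)+\frac1{200}\int\bigl(y|D|^2+\Gamma|W|^2\bigr)\leq V_n(R).
\end{equation}

\subsection{The case of equality}

Suppose that $\Vol B(p,R)=V_n(R)$. By \eqref{eq:final}, $W$ and $D$ vanish almost everywhere. Then \eqref{eq:zeta} gives $u=1$, so $\psi=1$ and $G=\nu$. Since $w=e^{F(r)}$ is $C^1$, so is $r$ on $B^*$. Hence each point of $B$ is joined to $p$ by a unique minimizing geodesic.

By \eqref{eq:S}, $\nabla^2r=S_0$ on $B^*$ off the cut locus. Consider a radial geodesic and a normal Jacobi field $U$ along it with $U(0)=0$. Before the cut point, and for $r<R$, we have $U'=S_0U$. The eigenspaces of $S_0$ are parallel along the geodesic. Therefore
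\begin{equation}\label{eq:jacobi}
U=a\sin r\cos r\,J\nu+\sin r\,E,
\end{equation}
where $a$ is constant, $E$ is parallel and orthogonal to $\nu$ and $J\nu$, and $U'(0)=aJ\nu+E$. By continuity, a cut point inside $B$ could not be conjugate to $p$. Together with the uniqueness of minimizing geodesics, this shows that $B$ contains no cut point.

Choose $o\in\CP^n$ and a complex linear isometry $I:T_o\CP^n\to T_pX$. Then $\exp_p\circ I\circ\exp_o^{-1}$ is a diffeomorphism from $B(o,R)$ onto $B$. Formula \eqref{eq:jacobi} holds on both manifolds, so the differential of this map is $I$ composed on each side with radial parallel transport. It is therefore isometric and commutes with $J$. The converse is clear, and Theorem~\ref{thm:main} is proved. \qed

\subsection{Proof of Corollary \ref{cor:main}}

Let $c_0=e^{-1/\delta^2}$ and $R_n=\arctan(\delta\sqrt n)$. For $R\leq R_n$ we apply Theorem~\ref{thm:main}. For $R>R_n$,
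\[
\frac{V_n(R)}{\Vol(\CP^n)}\geq\sin^{2n}R_n=\Bigl(1+\frac1{\delta^2n}\Bigr)^{-n}\geq c_0 .
\]
This proves the first assertion. The Ricci form dominates $2(n+1)$ times the K\"ahler form. Integrating top exterior powers gives
\[
\frac{\Vol(X)}{\Vol(\CP^n)}\leq\frac{c_1(X)^n}{(n+1)^n},
\]
and the second assertion follows. \qed

\section{Concluding remarks}

(1) Corollary~\ref{cor:main} and Zhang's bound $\Vol(X)\leq\Vol(\CP^n)$ give $\Vol B(p,R)\leq c_0^{-1}V_n(R)$ for every radius, with a constant independent of the dimension. Relative volume comparison, on the other hand, cannot hold at all radii, because products of projective lines have larger diameter than the model \cite{Liu11}.

\vspace{2mm}

(2) The restriction on the radius is used through the inequality $t\leq\delta^2b$, which makes $k$ small compared with $y$. When $r$ and $R$ are both within about $n^{-1/2}$ of $\pi/2$, the two weights can be comparable, and the terms called negligible in Section~\ref{sec:bochner} are no longer small. We leave the remaining case as a question.

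\emph{Let $X$ be a compact K\"ahler $n$-fold with $\Ric\geq2(n+1)g$ and $\Vol(X)>c_0\Vol(\CP^n)$. Does $\Vol B(p,R)\leq V_n(R)$ hold for $\arctan(\delta\sqrt n)<R<\pi/2$, in every dimension?}

\end{document}
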